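\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}

\def\R{{\mathbb R}}
\def\Prob{{\mathbb P}}
\def\E{{\mathbb E}}
\def\Vol{{\mathrm{Vol}}}
\def\vr{{\mathrm{vr}}}
\def\tr{{\mathrm{tr}}\,}
\def\Net{{\mathcal N}}
\def\Ill{{\mathcal I}}

\title{The illumination conjecture for convex bodies whose volume ratio is not almost maximal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove Hadwiger's illumination conjecture for all convex bodies in $\R^n$ with volume ratio
at most $c\sqrt n/(\log n\log\log n)$; the largest possible volume ratio is of order $\sqrt n$.
In particular, the conjecture holds for every body within that Banach--Mazur distance of the
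Euclidean ball, and for most projections of polylogarithmic codimension of an arbitrary isotropic body.
The proof combines random coverings by homothetic copies with an entropy argument.
\end{abstract}

\section{Introduction}

Let $K$ be a convex body in $\R^n$, that is, a compact convex set with interior points.
A direction $v$ {\it illuminates} a boundary point $x$ of $K$ if $x+tv$ lies in the interior of $K$
for some $t>0$. The least number of directions which together illuminate the whole boundary is the
{\it illumination number} $\Ill(K)$. It is also the least number of smaller positive homothets
of $K$ needed to cover $K$ (see \cite[Theorem~34.3]{BMS}).

H.~Hadwiger's conjecture \cite{H57} states that $\Ill(K)\leq 2^n$, and that only parallelotopes attain this value.
The planar case is classical, and a proof for $n=3$ was recently given by
D.~Aiger, S.~Har-Peled and G.~\v Zu\v zi\'c \cite{AHZ}.
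In high dimensions the conjecture has been confirmed for special families. These include
smooth bodies and zonoids (see the survey \cite{BKh}), bodies of constant width \cite{S88},
$1$-symmetric bodies \cite{T17}, small perturbations of the cube \cite{LT20},
and bodies at Banach--Mazur distance at most $2-\varepsilon$ from the ball (this follows from \cite[Theorem~1.2]{N16}).

For an arbitrary body, C.A.~Rogers' covering theorem \cite{R57} gives $\Ill(K)=O(4^n\sqrt n\log n)$, and
G.~Livshyts and K.~Tikhomirov \cite{LT16} showed that independent random translates achieve the same bound.
After improvements by H.~Huang, B.~Slomka, T.~Tkocz and B.-H.~Vritsiou \cite{HSTV} and by
M.~Campos, P.~van Hintum, R.~Morris and M.~Tiba \cite{CHMT}, Y.~Gorodzha \cite{G26} recently proved that
\begin{equation}\label{eq: Gorodzha}
\Ill(K)\leq(1+o(1))\,2^n\,n\log n.
\end{equation}
He showed that the fractional illumination number of M.~Nasz\'odi \cite{N09} is at most $2^n$,
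with equality only for parallelotopes. The factor $n\log n$ is the cost of turning a fractional covering
into a genuine one, so \eqref{eq: Gorodzha} does not by itself confirm the conjecture for any body.

The aim of this paper is to win that factor back for all bodies outside a narrow class.
We use two affine invariants. The first is the {\it volume ratio}
$$\vr(K):=\min\bigl\{\bigl(\Vol_n(K)/\Vol_n({\mathcal E})\bigr)^{1/n}:\ {\mathcal E}\subset K\mbox{ is an ellipsoid}\bigr\}.$$
It is always $O(\sqrt n)$ (see K.~Ball \cite{B91}), and it is of that order for the cube.
The second measures the contribution of the distant part of the boundary.
Put $K$ in {\it isotropic position}, so that a uniform random point of $K$ has mean zero and identity covariance.
For $R>0$, let $w_R(K)$ be the supremum of $\Vol_n(P)/\Vol_n(K)$ over all representations
$K=P\cap L$ with convex bodies $P\subset 2K$ and $L\supset RB_2^n$, where $B_2^n$ is the Euclidean unit ball.
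For a polytope, one may obtain $P$ by deleting the facets whose hyperplanes are at distance more than $R$ from the origin,
and intersecting the result with $2K$. Set
$$\kappa(K):=\max\Bigl\{\frac{\sqrt n}{\vr(K)\log\log n},\ \sup_{0<R\leq n}\frac Rn\log w_R(K)\Bigr\}.$$
As in \cite{LT16}, we allow the covering homothets to have different sizes. Our main result is the following:

\begin{theor}\label{covering}
There are universal constants $C,c>0$ with the following property.
Let $n$ be sufficiently large, let $K$ be a convex body in $\R^n$, let $\theta\in(0,1)$, and let
$\lambda_1,\dots,\lambda_m\in[\theta,1)$ satisfy
$$\sum_{i=1}^m{\lambda_i}^n\geq C\,n\log(n/\theta)\,2^ne^{-c\kappa(K)}.$$
Then there are independent random vectors $U_1,\dots,U_m$, with the law of $U_i$ determined by $K$, $\theta$ and $\lambda_i$,
such that the sets $U_i+\lambda_iK$ cover $K$ with probability at least $1-e^{-n}$.
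\end{theor}

Here and below $C,c>0$ denote universal constants, which may change from one statement to another.
Taking all the ratios equal, we obtain:

\begin{cor}\label{illumination}
Let $n$ be sufficiently large. Every convex body $K$ in $\R^n$ satisfies
$$\Ill(K)\leq C\,n\log n\;2^ne^{-c\kappa(K)}.$$
In particular, $\Ill(K)<2^n$ under each of the following conditions:
\begin{itemize}
\item[{\rm(a)}] $\displaystyle\vr(K)\leq\frac{c\sqrt n}{\log n\,\log\log n}$;
\item[{\rm(b)}] $w_R(K)\geq\exp(Cn\log n/R)$ for some $R\in(0,n]$.
\end{itemize}
\end{cor}

The cube shows that the threshold in (a) is sharp up to the factor $\log n\log\log n$.
The condition involves no symmetry or boundary regularity, and it is stable under large deformations,
since $\vr(K)\leq d(K,L)\,\vr(L)$ for the Banach--Mazur distance $d$.
Thus the conjecture holds for all bodies within distance $c\sqrt n/(\log n\log\log n)$ of the ball or of the cross-polytope.
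For comparison, {\it every} centrally symmetric body is within distance $\sqrt n$ of the ball.
By the theorem of J.~Bourgain and V.~Milman \cite{BM}, condition (a) also holds in high dimensions for the unit balls of
spaces with bounded cotype~$2$ constant, such as the polars of zonoids.
Condition (b) applies to many bodies of large volume ratio. It says that in a polytopal counterexample, deleting all facets at distance
more than $C\varepsilon^{-1}\log n$ increases the volume inside $2K$ at most $e^{\varepsilon n}$ times.

The next statement shows that any body can be brought into the range of (a) by discarding a few dimensions.

\begin{cor}\label{projections}
Let $n$ be sufficiently large, let $m:=\lceil\log^5n\rceil$, and let $K$ be an isotropic convex body in $\R^{n+m}$.
Let $P_E$ be the orthogonal projection onto a uniformly distributed random $n$-dimensional subspace $E$.
Then $\Ill(P_EK)<2^n$ with probability at least $1-1/n$.
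\end{cor}

\bigskip

Theorem~\ref{covering} also applies to the parameter $f_n(K)$ studied in \cite{LT16}. This is the infimum of the numbers $f$
such that, whenever $\lambda_i\in[0,1)$ and $\sum{\lambda_i}^n>f$, suitable translates of the sets $\lambda_iK$ cover $K$.
For the cube it equals $2^n-1$ (A.~Meir and L.~Moser \cite{MM68}).
Improving on J.~Januszewski \cite{J03} and M.~Nasz\'odi \cite{N10}, the paper \cite{LT16} gives
$f_n(K)=O(4^n\sqrt n\log n)$ in general and $f_n(K)=O(2^nn\log n)$ in the symmetric case.

\begin{cor}\label{fn}
Let $n$ be sufficiently large. Every convex body $K$ in $\R^n$ satisfies
$$f_n(K)\leq C\,n\log n\;2^ne^{-c\kappa(K)}.$$
In particular, under condition {\rm(a)} or {\rm(b)}, $f_n(K)$ is smaller than its value for the cube.
\end{cor}

\bigskip

We stress that we do not prove the conjecture in full. For example, a polytope with polynomially many facets
has volume ratio at least of order $\sqrt{n/\log n}$, so (a) does not apply to it.

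Let us describe the method. By duality, a body that is hard to cover carries a random point $X$ which no smaller homothet
captures with probability much above $2^{-n}$. The reflection identity behind Gorodzha's proof then shows
that a uniform point of $K$ stays almost uniform when it is repeatedly averaged with copies of $X$.
We apply to the resulting point a linear map which expands along the largest ellipsoid in $K$.
The map increases entropy, so the image has to protrude from $K$.
On the other hand, each averaging step halves the protrusion and adds little to it, because
the supporting hyperplane responsible for the protrusion carries little information about $X$.
Comparing the law of an average of independent points with the uniform law is an idea from \cite{HSTV},
and iterated averages appear in \cite{CHMT}. Bounding the bias of an adaptively chosen functional by mutual information
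is a standard device in statistics; see D.~Russo and J.~Zou \cite{RZ}.
Theorem~\ref{covering} is proved in Section~\ref{s: main}, and the corollaries in Section~\ref{s: cor}.

\section{Notation and preliminaries}

Throughout, $n$ is large and logarithms are natural. We write $|\cdot|$ for the Euclidean norm, $\|A\|$ for the operator norm
of a matrix, $t_+:=\max(t,0)$, and $G$ for a standard Gaussian vector. Constants with an index keep their value.
If $L$ is a convex body with the origin in its interior, then $\|y\|_L:=\min\{t\geq0:\,y\in tL\}$.
This function is differentiable almost everywhere, and its gradient $\phi$ at a point $y$ satisfies
$\langle\phi,y\rangle=\|y\|_L$ and $\langle\phi,z\rangle\leq\|z\|_L$ for all $z$.

Let $K$ be an isotropic convex body in $\R^n$, and let $Z$ be uniformly distributed in $K$. We use four known facts.
By \cite{KLS},
\begin{equation}\label{eq: inclusion}
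B_2^n\subset K\subset(n+1)B_2^n.
\end{equation}
By Borell's lemma (see \cite{AGM}), there is $C_0\geq1$ such that
\begin{equation}\label{eq: Borell}
\E\exp\bigl(|\langle\psi,Z\rangle|/C_0\bigr)\leq2\quad\mbox{for all }\psi\in B_2^n.
\end{equation}
The solution of the slicing problem by B.~Klartag and J.~Lehec \cite{KL} states that
\begin{equation}\label{eq: slicing}
\Vol_n(K)^{1/n}\geq c.
\end{equation}
Finally, every non-negative, convex, positively $1$-homogeneous function $q$ on $\R^n$ satisfies
$$\frac c{\log n}\,\E q(G)\leq\E q(Z)\leq C\log n\;\E q(G)$$
(P.~Bizeul and B.~Klartag \cite[Theorem~1.5 and Corollary~1.6]{BK}; the upper bound is due to R.~Eldan and J.~Lehec \cite{EL}).
For a symmetric matrix $A$, Jensen's inequality gives $\E\|AG\|_K\leq\|A\|\,\E\|G\|_K$. Since $\|Z\|_K\leq1$, it follows that
\begin{equation}\label{eq: comparison}
\E\|G\|_K\leq C\log n\qquad\mbox{and}\qquad\E\|AZ\|_K\leq C\|A\|\log^2n.
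\end{equation}

For a random vector $Y$ with a bounded, compactly supported density $\rho$, let $h(Y):=-\int\rho\log\rho$ be its entropy.
By Jensen's inequality,
\begin{equation}\label{eq: Jensen}
-\log\int\rho^2\leq h(Y)\leq\E\Phi(Y)+\log\int e^{-\Phi}
\end{equation}
for every continuous function $\Phi$. Suppose that $X$ takes finitely many values, that $V$ is independent of $X$ and has a bounded, compactly supported density,
and that $Y=V+\xi(X)$ for some function $\xi$. Then the mutual information of $X$ and $Y$ is
$I(X;Y)=h(Y)-h(V)$. The Donsker--Varadhan inequality states that, for bounded measurable $\Phi$,
\begin{equation}\label{eq: DV}
\E\Phi(X,Y)\leq I(X;Y)+\log\E\exp\Phi(X',Y),
\end{equation}
where $X'$ is a copy of $X$ independent of $Y$.

The first lemma says that a vector with large entropy must protrude from $K$.

\begin{lemma}\label{protrusion}
Let $o$ be an interior point of a convex body $K$, and set $F(y):=\bigl(\|y-o\|_{K-o}-1\bigr)_+$.
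Then every random vector $Y$ with a bounded, compactly supported density satisfies
$$h(Y)\leq\log\bigl(2\Vol_n(K)\bigr)+2n\,\E F(Y).$$
\end{lemma}
\begin{proof}
Apply \eqref{eq: Jensen} with $\Phi=2nF$. Since $\Vol_n\{F\leq t\}=(1+t)^n\Vol_n(K)$ for $t\geq0$, we have
$$\int e^{-2nF}=\Vol_n(K)\Bigl(1+\int_0^\infty n(1+t)^{n-1}e^{-2nt}\,dt\Bigr)\leq2\Vol_n(K).$$
\end{proof}

The second lemma is a dual form of Gorodzha's argument \cite[Proposition~1]{G26}.
We state it for general densities so that it can be iterated.

\begin{lemma}\label{averaging}
Let $K$ be a convex body, let $\lambda\in(0,1]$, and let $X$ be a random vector taking finitely many values, all in $K$.
Define the number $k$ by
\begin{equation}\label{eq: k}
\max_{u\in\R^n}\Prob\{X\in u+\lambda K\}=\Bigl(\frac\lambda{1+\lambda}\Bigr)^ne^k.
\end{equation}
Let $V$ be independent of $X$, with a bounded density $\rho$ vanishing outside $K$.
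Then the density $\widetilde\rho$ of $(X+\lambda V)/(1+\lambda)$ is bounded, vanishes outside $K$, and satisfies
$$\int{\widetilde\rho\,}^2\leq e^k\int\rho^2.$$
In particular, $k\geq0$.
\end{lemma}
\begin{proof}
Let $p$ be the left hand side of \eqref{eq: k}, let $\nu_x:=\Prob\{X=x\}$, and let $\sigma$ be the density of $\lambda V$.
The substitution $u=x+y-w$ shows that
$$\int\sigma(w-x)\sigma(w-y)\,dw=\int\sigma(y-u)\sigma(x-u)\,du.$$
Further, $\sigma(x-u)=0$ unless $x\in u+\lambda K$. Hence, by the Cauchy--Schwarz inequality,
\begin{align*}
\int\Bigl(\sum_x\nu_x\,\sigma(w-x)\Bigr)^2dw&=\int\Bigl(\sum_x\nu_x\,\sigma(x-u)\Bigr)^2du\\
&\leq p\int\sum_x\nu_x\,\sigma(x-u)^2\,du=p\,\lambda^{-n}\int\rho^2.
\end{align*}
The left hand side equals $(1+\lambda)^{-n}\int{\widetilde\rho\,}^2$, which proves the inequality.
The density $\widetilde\rho$ vanishes outside $K$ by convexity, so $\int{\widetilde\rho\,}^2\geq1/\Vol_n(K)$.
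Taking $V$ uniform in $K$, we get $k\geq0$.
\end{proof}

\section{Proof of Theorem~\ref{covering}}\label{s: main}

The heart of the matter is the following improvement of the bound $k\geq0$.

\begin{prop}\label{gain}
Let $K$, $\lambda$, $X$ and $k$ be as in Lemma~\ref{averaging}, and assume that $\lambda\geq1/2$. Then
$$k\geq c\,\kappa(K)-2.$$
\end{prop}

The statement is affinely invariant, so we assume that $K$ is isotropic. Let $Z_0=Z$ be uniform in $K$,
and let $X_1,X_2,\dots$ be copies of $X$, with all these vectors jointly independent. Define
$$Z_{j+1}:=\frac{X_{j+1}+\lambda Z_j}{1+\lambda},\qquad j=0,1,\dots,$$
and let $\rho_j$ be the density of $Z_j$. By Lemma~\ref{averaging} and \eqref{eq: Jensen},
\begin{equation}\label{eq: almost uniform}
\int{\rho_j}^2\leq\frac{e^{jk}}{\Vol_n(K)}\qquad\mbox{and}\qquad h(Z_j)\geq\log\Vol_n(K)-jk.
\end{equation}
We first show that a unit functional chosen with little knowledge of $X$ is typically small on $X$.

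\begin{lemma}\label{information}
Let $Y=V+\xi(X)$ be as in \eqref{eq: DV}, and let $\psi:\R^n\to B_2^n$ be measurable. Then, with $C_1:=4C_0$,
$$\E|\langle\psi(Y),X\rangle|\leq C_1\bigl(I(X;Y)+k+1\bigr).$$
\end{lemma}
\begin{proof}
Fix $v\in B_2^n$. We have $\E(Z_1\,|\,X_1)=X_1/(1+\lambda)$ and $1+\lambda\leq2$. Therefore Jensen's inequality,
the Cauchy--Schwarz inequality, \eqref{eq: almost uniform} and \eqref{eq: Borell} give
\begin{align*}
\E\exp\frac{|\langle v,X\rangle|}{4C_0}&\leq\E\exp\frac{|\langle v,Z_1\rangle|}{2C_0}\\
&\leq\Bigl(\int{\rho_1}^2\Bigr)^{1/2}\Bigl(\int_K\exp\frac{|\langle v,z\rangle|}{C_0}\,dz\Bigr)^{1/2}\leq(2e^k)^{1/2}.
\end{align*}
It remains to apply \eqref{eq: DV} to $\Phi(x,y):=|\langle\psi(y),x\rangle|/C_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{gain}]
We treat the two terms in the definition of $\kappa(K)$ separately.

\medskip

\textbf{Step 1: the volume ratio.}
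Let $z_0+MB_2^n$ be the ellipsoid of largest volume in $K$, where $M$ is symmetric and positive definite, and put $r:=(\det M)^{1/n}$.
By \eqref{eq: inclusion}, $\|M\|\leq n+1$. Since $\Vol_n(B_2^n)^{1/n}\leq C/\sqrt n$, inequality \eqref{eq: slicing} gives
$$r\geq\frac{c\sqrt n}{\vr(K)}.$$
So it is enough to show that
\begin{equation}\label{eq: step one}
k\geq\frac{c\,r}{\log\log n}-1.
\end{equation}
As $k\geq0$, we may assume that $r\geq1$.

Let $A$ be obtained from $M$ by replacing each eigenvalue $t$ with $\min\bigl(t,\,r\log(n+1)\bigr)$. We claim that
\begin{equation}\label{eq: trace}
\tr A\geq rn/e.
\end{equation}
Indeed, if at least $n/\log(n+1)$ eigenvalues were changed, then these alone contribute at least $rn$ to the trace.
Otherwise, each changed eigenvalue was divided by at most $n+1$, so $\det A\geq e^{-n}\det M$, and \eqref{eq: trace}
follows from the inequality between the arithmetic and geometric means.

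Set
$$s:=\frac1{32C_1n},\qquad T:={\rm Id}+sA.$$
Since $s\|A\|\leq1$, we get from \eqref{eq: trace} that, for a universal constant $c_1>0$,
\begin{equation}\label{eq: determinant}
\log\det T\geq\frac s2\,\tr A\geq c_1r.
\end{equation}

Let $F$ be the function from Lemma~\ref{protrusion} with $o:=z_0/2$. It is convex and vanishes on $K$.
As $K$ is convex and contains both $0$ and $z_0+MB_2^n$, we have
$$K-o\supset\tfrac12K\qquad\mbox{and}\qquad K-o\supset\tfrac12MB_2^n.$$
The second inclusion shows that, almost everywhere,
\begin{equation}\label{eq: gradient}
|A\nabla F|\leq|M\nabla F|\leq2.
\end{equation}
We measure the protrusion of $TZ_j$ from $K$ by
$$D_j:=n\,\E F(TZ_j).$$
The first inclusion gives $F(Z+sAZ)\leq2s\|AZ\|_K$. Hence, by \eqref{eq: comparison},
\begin{equation}\label{eq: start}
D_0\leq C\,r\log^3n.
\end{equation}

Next, we bound $D_{j+1}$ in terms of $D_j$. Put
$$Y_j:=TZ_j+\frac s\lambda\,AX_{j+1},\qquad D_j':=n\,\E F(Y_j).$$
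Then
$$TZ_{j+1}=\frac1{1+\lambda}\,X_{j+1}+\frac\lambda{1+\lambda}\,Y_j.$$
Since $F(X_{j+1})=0$ and $\lambda\leq1$, convexity yields
\begin{equation}\label{eq: halving}
D_{j+1}\leq\tfrac12D_j'.
\end{equation}
The vector $Y_j$ has a density, so $F$ is almost surely differentiable at $Y_j$. By convexity again,
$$F(Y_j)\leq F(TZ_j)+\frac s\lambda\,\bigl\langle A\nabla F(Y_j),X_{j+1}\bigr\rangle.$$
In view of \eqref{eq: gradient}, Lemma~\ref{information} applies with $\psi=\frac12A\nabla F$. Using $\lambda\geq1/2$ and the choice of $s$, we get
$$D_j'\leq D_j+4nsC_1\bigl(I(X_{j+1};Y_j)+k+1\bigr)=D_j+\tfrac18\bigl(I(X_{j+1};Y_j)+k+1\bigr).$$
The mutual information is, in turn, controlled by $D_j'$. Indeed, $h(TZ_j)\geq h(Z_j)$, so Lemma~\ref{protrusion}
and \eqref{eq: almost uniform} give
$$I(X_{j+1};Y_j)=h(Y_j)-h(TZ_j)\leq\log2+2D_j'+jk.$$
Therefore $D_j'\leq D_j+\frac14D_j'+\frac18\bigl((j+1)k+2\bigr)$. Together with \eqref{eq: halving}, this implies
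$$D_{j+1}\leq\frac23\,D_j+\frac{(j+1)k+2}{12}.$$
Summing the geometric series, we obtain for every $l\geq1$
$$D_l\leq\Bigl(\frac23\Bigr)^lD_0+\frac{lk+2}4.$$

On the other hand, by \eqref{eq: almost uniform} and Lemma~\ref{protrusion},
$$\log\det T+\log\Vol_n(K)-lk\leq h(TZ_l)\leq\log\bigl(2\Vol_n(K)\bigr)+2D_l.$$
Combining the last two relations with \eqref{eq: determinant}, we arrive at
$$c_1r\leq2\Bigl(\frac23\Bigr)^lD_0+2lk+2.$$
Take $l:=\lceil10\log\log n\rceil$, so that $(2/3)^l\leq\log^{-4}n$. By \eqref{eq: start}, the first term on the right
is at most $c_1r/2$ when $n$ is large. This proves \eqref{eq: step one}.

\medskip

\textbf{Step 2: the distant part of the boundary.}
Let $0<R\leq n$, and let $K=P\cap L$, where $P\subset2K$ and $L\supset RB_2^n$. We will show that
\begin{equation}\label{eq: step two}
k+2\geq\frac R{48C_1n}\,\log\frac{\Vol_n(P)}{\Vol_n(K)}.
\end{equation}
The logarithm is at most $n$, so we may assume that $k+1\leq R/(8C_1)$.

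Put $\delta:=R/(8C_1n)\leq1$ and $Y:=Z+\delta X_1$. Since $Y\in(1+\delta)K$, we have
$$I(X_1;Y)=h(Y)-h(Z)\leq n\log(1+\delta)\leq n\delta.$$
Let $\phi$ be the gradient of $\|\cdot\|_L$ at $Y$. Then $|\phi|\leq1/R$, and Lemma~\ref{information} gives
$$\E|\langle\phi,X_1\rangle|\leq\frac{C_1}R\,(n\delta+k+1)\leq\frac14.$$
Thus $\langle\phi,X_1\rangle\leq1/2$ with probability at least $1/2$. On this event, since $K\subset L$,
$$\|Y\|_L=\langle\phi,Z\rangle+\delta\langle\phi,X_1\rangle\leq1+\delta/2,$$
and hence
$$\|Z_1\|_L=\frac{\|(1-\lambda\delta)X_1+\lambda Y\|_L}{1+\lambda}\leq1-\frac{\lambda\delta}{2(1+\lambda)}\leq\tau,
\qquad\mbox{where }\tau:=1-\frac\delta6.$$
By the Cauchy--Schwarz inequality and \eqref{eq: almost uniform},
$$\frac14\leq\Prob\{Z_1\in K\cap\tau L\}^2\leq e^k\,\frac{\Vol_n(K\cap\tau L)}{\Vol_n(K)}.$$
The function $g(t):=\log\Vol_n(P\cap tL)$ is concave by the Brunn--Minkowski inequality. We have
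$P\cap\tau L=K\cap\tau L$, $P\cap L=K$ and $P\cap2L=P$. Therefore
$$\log\frac{\Vol_n(P)}{\Vol_n(K)}=g(2)-g(1)\leq\frac{g(1)-g(\tau)}{1-\tau}\leq\frac6\delta\,(k+\log4),$$
which gives \eqref{eq: step two}. The proposition follows from \eqref{eq: step one} and \eqref{eq: step two}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{covering}]
We may assume that $K$ is isotropic and that the constant $c$ in Proposition~\ref{gain} is at most $1/4$. Note that $\kappa(K)\leq n$.
Let $\Net$ be a maximal subset of $K$ with pairwise Euclidean distances greater than $\theta/n$.
By \eqref{eq: inclusion} and a comparison of volumes,
$$K\subset\Net+\frac\theta nK\qquad\mbox{and}\qquad\#\Net\leq\Bigl(1+\frac{2n(n+1)}\theta\Bigr)^n\leq\Bigl(\frac{3n^2}\theta\Bigr)^n.$$

Fix $i$, and put $\lambda_i':=(1-1/n)\lambda_i$. Every random vector $X$ with values in $\Net$ satisfies
$$\max_{u\in\R^n}\Prob\{X\in u+\lambda_i'K\}\geq\Bigl(\frac{\lambda_i'}2\Bigr)^ne^{c\kappa(K)-2}
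\geq p_i:=\frac{{\lambda_i}^n\,e^{c\kappa(K)}}{30\cdot2^n}.$$
For $\lambda_i'\geq1/2$, the first inequality follows from Proposition~\ref{gain}. For $\lambda_i'<1/2$, it follows from the bound
$k\geq0$ in Lemma~\ref{averaging}, because $(1+\lambda_i')^{-n}\geq(2/3)^n\geq2^{-n}e^{n/4}$.

The translates of $\lambda_i'K$ cut out only finitely many subsets of $\Net$. By the minimax theorem for finite games,
there is a random vector $U_i$ such that
$$\Prob\{y\in U_i+\lambda_i'K\}\geq p_i\quad\mbox{for every }y\in\Net.$$
Choose $U_1,\dots,U_m$ independently. The probability that some point of $\Net$ lies in none of the sets $U_i+\lambda_i'K$ is at most
$$\Bigl(\frac{3n^2}\theta\Bigr)^n\exp\Bigl(-\sum_{i=1}^mp_i\Bigr)\leq e^{-n},$$
provided that the constant $C$ in the theorem is at least $90$. Outside this event the sets $U_i+\lambda_iK$ cover $K$,
since $\lambda_i'+\theta/n\leq\lambda_i$.
\end{proof}

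\section{Proof of the Corollaries}\label{s: cor}

\subsection{Proof of Corollary~\ref{illumination}}

Let $C,c$ be the constants of Theorem~\ref{covering}. Since $c\leq1/4$ and $\kappa(K)\leq n$, we have
\begin{equation}\label{eq: large}
2^ne^{-c\kappa(K)}\geq(3/2)^n.
\end{equation}
Apply the theorem with $\theta=1/2$ and $\lambda_1=\dots=\lambda_m=1-1/n$. As $(1-1/n)^n\geq1/4$, it shows that $K$ is covered by
$$m=\bigl\lceil4C\,n\log(2n)\,2^ne^{-c\kappa(K)}\bigr\rceil$$
smaller homothets. This gives the bound on $\Ill(K)$. If the constants in (a) and (b) are chosen suitably, then each of these
conditions implies $c\kappa(K)\geq2\log n$, and so $m<2^n$ for large $n$.

\subsection{Proof of Corollary~\ref{projections}}

Put $N:=n+m$ and $S:=K\cap(-K)$. By \eqref{eq: comparison},
$$\E\|G\|_S\leq2\,\E\|G\|_K\leq C\log n.$$
The low $M^*$ estimate of A.~Pajor and N.~Tomczak-Jaegermann \cite{PT} (see also \cite{AGM}) states that a random subspace $E$ of codimension $m$ satisfies
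$$S^\circ\cap E\subset\frac{C\,\E\|G\|_S}{\sqrt m}\,B_2^N$$
with probability at least $1-Ce^{-cm}\geq1-1/n$. Here $S^\circ$ is the polar of $S$. On this event, by polarity,
$P_EK$ contains an $n$-dimensional Euclidean ball of radius $c\sqrt m/\log n$.

To bound the volume of the projection, we use the inequality of C.A.~Rogers and G.C.~Shephard \cite{RS58}:
$$\Vol_n(P_EK)\,\Vol_m(K\cap E^\perp)\leq{N\choose m}\Vol_N(K).$$
By \eqref{eq: inclusion}, $\Vol_m(K\cap E^\perp)\geq\Vol_m(B_2^m)\geq m^{-m/2}$.
Further, $\Vol_N(K)\leq(2\pi e)^{N/2}$, by \eqref{eq: Jensen} with $Y=Z$ and $\Phi(y)=|y|^2/2$.
Hence $\Vol_n(P_EK)\leq N^{2m}(2\pi e)^{N/2}\leq C^n$, and
$$\vr(P_EK)\leq\frac{C\sqrt n\log n}{\sqrt m}\leq\frac{C\sqrt n}{\log^{3/2}n}.$$
For large $n$, condition (a) of Corollary~\ref{illumination} is satisfied.

\subsection{Proof of Corollary~\ref{fn}}

Very small homothets are handled by the method of \cite[Section~4.2]{LT16}. We include the details, since we need a different threshold.

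\begin{lemma}\label{small}
Let $K$ be a convex body in $\R^n$, and let finitely many numbers $\lambda_i\in(0,n^{-5})$ satisfy $\sum{\lambda_i}^n\geq n^3$.
Then suitable translates of the sets $\lambda_iK$ cover $K$.
\end{lemma}
\begin{proof}
Assume that $K$ is isotropic. For $j\geq0$, put
$$a_j:=2^{-j}n^{-2},\qquad J_j:=\bigl\{i:\ a_{j+1}\leq n^3\lambda_i<a_j\bigr\}.$$
We claim that a subset $J\subset J_j$ with $\sum_{i\in J}\Vol_n(\lambda_iK)\geq n^2{a_j}^n$ suffices to cover a cube $Q$ of side $a_j$.
For $i\in J$, choose $U_i$ independently and uniformly in the concentric cube of side $(1+4n^{-2})a_j$, whose volume is at most $2{a_j}^n$.
By \eqref{eq: inclusion}, this cube contains $y-\lambda_iK$ for each $y\in Q$. Hence
$$\Prob\bigl\{y\in U_i+(1-1/n)\lambda_iK\bigr\}\geq\frac{\Vol_n(\lambda_iK)}{8{a_j}^n}.$$
Divide $Q$ into $n^{5n}$ congruent cubes. Since $n^{5n}e^{-n^2/8}<1$, with positive probability the sets
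$U_i+(1-1/n)\lambda_iK$ cover all their centers. Every point of $Q$ is within distance $a_jn^{-4}/2\leq\lambda_i/n$ of a center,
and $B_2^n\subset K$, so the claim follows.

Each $i\in J_j$ satisfies $\Vol_n(\lambda_iK)\leq{a_j}^n$. We can therefore split $J_j$ into groups of total volume between
$n^2{a_j}^n$ and $(n^2+1){a_j}^n$, and a remainder of total volume less than $n^2{a_j}^n$. All the remainders together have volume at most
$2n^{2-2n}\leq\Vol_n(K)$. By the claim, the groups cover cubes with sides of the form $a_j$ and with total volume at least
$$\frac{n^3-1}{n^2+1}\,\Vol_n(K)\geq2\Vol_n(K).$$
The cells of the grid of mesh $a_0$ that meet $K$ lie in $(1+n^{-3/2})K$, so their total volume is at most $2\Vol_n(K)$.
Place our cubes in order of decreasing size, each onto a still uncovered dyadic subcube of one of these cells.
No overlaps occur, so the process ends with all the cells covered.
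\end{proof}

\begin{proof}[Proof of Corollary~\ref{fn}]
Let $C,c$ be the constants of Theorem~\ref{covering}, and suppose that
$$\sum{\lambda_i}^n>6C\,n\log n\;2^ne^{-c\kappa(K)}+n^3.$$
We may keep only finitely many terms, all positive. If the terms with $\lambda_i<n^{-5}$ contribute at least $n^3$, then Lemma~\ref{small} applies.
Otherwise, Theorem~\ref{covering} with $\theta=n^{-5}$ applies to the remaining terms. By \eqref{eq: large}, the summand $n^3$
can be absorbed into the constant. Under (a) or (b) we have $c\kappa(K)\geq2\log n$, and the resulting bound is less than $2^n-1$ for large $n$.
\end{proof}

\end{document}
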